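\documentclass[letterpaper,11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\w}{\mathbf{w}}
\newcommand{\eps}{\varepsilon}
\newcommand{\conn}{\leftrightarrow}
\newcommand{\nconn}{\nleftrightarrow}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\wmsf}{\mathrm{WMSF}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\kl}{kl}
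\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Cluster repulsion on quasi-transitive graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in Bernoulli$(p)$ bond percolation on any quasi-transitive graph, and for every $p$, almost surely any two distinct clusters neighbor each other in only finitely many places. This answers a 1999 question of H\"aggstr\"om, Peres, and Schonmann. The statement was known for unimodular graphs, while for nonunimodular ones it was only known that the set of such places has finite weight. The proof does not use mass transport. Its main ingredient is an entropy inequality, valid on every graph, which shows that conditioning on two connections in distinct clusters barely changes the law of a third cluster that is unlikely to be one of them. We also extend relentless merging to all quasi-transitive graphs, and show that the trees of the Wired Minimal Spanning Forest of a nonunimodular transitive graph are one-ended.
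\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
Let $G=(V,E)$ be an infinite connected locally finite quasi-transitive graph. When Bernoulli$(p)$ bond percolation on $G$ has several infinite clusters, it is natural to ask how close they come to each other. Every edge between two distinct clusters is closed, so one expects few such edges. This does not follow from the Borel--Cantelli lemma, because the configuration itself decides where these edges are. Following H\"aggstr\"om, Peres, and Schonmann, we say that $G$ exhibits \textbf{cluster repulsion} at $p$ if a.s.\ any two distinct infinite clusters are joined by only finitely many edges of $G$.

\begin{ques}[{\cite[p.~87]{HPS99}}]\label{ques:HPS}
Does every quasi-transitive graph exhibit cluster repulsion at every $p$?
\end{ques}

We prove that the answer is positive; see Theorem~\ref{thm:repulsion}.

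The open case was that of nonunimodular graphs. Their vertices carry nontrivial weights, and an infinite set of vertices is called light or heavy according to whether its total weight is finite or infinite. Many unimodular theorems have weighted analogs for heavy sets \cite{Tang19,CTT22,TT25}. Light infinite clusters, however, have no unimodular counterpart, and they occur on every nonunimodular quasi-transitive graph \cite{Hut20}. They also shape spanning forests. Chatterjee, Chen, and Terlov \cite{CCT26} identified the small-$\beta$ limit of their wired $\beta$-skewed forests: it consists of the Wired Minimal Spanning Forest ($\wmsf$) and of the edges that merge an infinite light cluster with another infinite cluster as $p$ increases. Besides answering Question~\ref{ques:HPS}, we remove the assumption of unimodularity from two classical results on these objects, namely relentless merging of infinite clusters \cite{HPS99} and, for transitive graphs, one-endedness of the trees of $\wmsf$ \cite{LPS06}.

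\subsection{Earlier work on cluster repulsion}
It was observed in \cite{HPS99} that repulsion holds at $p$ whenever all two-point connection probabilities are continuous at $p$. This leaves countably many possible exceptions. Discontinuities do occur, for instance at the uniqueness threshold of the product of a $3$-regular tree and $\mathbb Z$; see \cite[Section 5.1]{HH21}.

Tim\'ar \cite{Tim06a} answered Question~\ref{ques:HPS} for unimodular graphs. Recently, Bell, Chu, Rodgers, Terlov, and Tserunyan \cite{BCRTT} proved that on every quasi-transitive graph the set of vertices of one cluster that neighbor another given cluster is light. Both works assume that a touching set is infinite (resp.\ heavy), make it branch by local modifications, and then use the Mass Transport Principle to show that it is too large. The weighted form of this argument gives no information about light touching sets. In particular, it says nothing about two light clusters.

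\subsection{Outline of the proof}
Fix neighbors $x,y$, and let $N$ be the number of edges between their clusters when these are distinct. Suppose that $N=\infty$ with positive probability at $p$. As in \cite{HPS99,BCRTT}, we use monotonicity of the two-point function. It provides parameters $q$ slightly below $p$ at which $N$ has finite mean but is very large with probability bounded from below.

Call a vertex of the cluster of $x$ a \emph{gate} if it neighbors the cluster of $y$ and separates $x$ from many other such vertices. An extinction argument shows that the expected number of gates is a small fraction of $\E_qN$. On the other hand, we can create a gate near a place where the two clusters touch. We find there a second pair of clusters that touch many times, and we attach one of them to the cluster of $x$ and the other to the cluster of $y$. If this can be done at a bounded cost, then the expected number of gates is comparable to $\E_qN$, a contradiction.

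The difficulty is to find the second pair. We are conditioning on two long connections in distinct clusters, a rare and nonmonotone event that could make the whole neighborhood atypical. We first use an inequality of Gladkov \cite{Gla24} to find a nearby edge that both clusters are likely to miss. We then prove that the clusters at such an edge have almost their unconditioned law (Theorem~\ref{thm:separation}). Neither step uses weights, so the argument is also a new proof of Tim\'ar's theorem.

\subsection{Organization}
Section~\ref{sec:prelim} fixes notation and lists the results that we quote. Our theorems are stated and discussed in Section~\ref{sec:main}. Section~\ref{sec:separation} proves the entropy inequality, Section~\ref{sec:gates} bounds the number of gates, and Section~\ref{sec:repulsion} combines the two to prove cluster repulsion. Sections~\ref{sec:merging} and~\ref{sec:wmsf} treat relentless merging and $\wmsf$, respectively.

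%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries}\label{sec:prelim}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
All graphs are simple, countable, and locally finite. Quasi-transitive graphs are in addition infinite and connected, and $\Delta$ denotes their maximum degree. We write $G-S$ for the graph obtained by deleting a set $S$ of vertices.

Let $\pr_p$ and $\E_p$ denote probability and expectation for Bernoulli$(p)$ bond percolation. We write $C(x)$ for the cluster of $x$, usually viewed as a set of vertices, and $\tau_p(x,y):=\pr_p(x\conn y)$ for the \textbf{two-point function}. Given i.i.d.\ $\mathrm{Uniform}[0,1]$ labels $(U_e)_{e\in E}$, the configurations $G[p]:=\{e:U_e\le p\}$ form the \textbf{monotone coupling}. As usual, $p_c$ and $p_u$ are the thresholds for existence and uniqueness of an infinite cluster.

We use two standard properties of $\pr_p$. The \textbf{Markov property} says that the edges not examined by an exploration are still independent and open with probability $p$. In particular, given $C(y)=B$, the edges with exactly one endpoint in $B$ are closed and the configuration on $G-B$ is Bernoulli$(p)$ percolation. The same holds for a union of two clusters. The \textbf{finite energy} property says that if every configuration in an event $\cE$ can be turned into one in $\cE'$ by altering edges within a fixed set of at most $k$ edges, then
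\begin{equation}\label{eq:energy}
\pr_p(\cE')\ge (p(1-p))^k\,\pr_p(\cE).
\end{equation}

For a quasi-transitive graph let $\Gamma=\Aut(G)$, and define the \textbf{weight} of a vertex $v$, relative to a reference vertex $o$, by $\w(v):=|\Gamma_vo|/|\Gamma_ov|$. Ratios of weights are $\Gamma$-invariant and do not depend on $o$. The graph is \textbf{unimodular} if $\w$ is constant on each orbit. Otherwise every orbit contains vertices of arbitrarily small weight, and $G$ is nonamenable \cite[Chapter 8]{LP16}. A set is \textbf{light} if its total weight is finite and \textbf{heavy} otherwise, and $p_h$ is the threshold for the existence of a heavy cluster. Weights enter our proofs only in Section~\ref{sec:merging}.

The proof of cluster repulsion relies on the following two results.

\begin{thm}[{Gladkov \cite[Theorem 1.1]{Gla24}}]\label{thm:gladkov}
For any graph, any $p$, and any vertices $a,b,c$,
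\[
\pr_p(a\conn b\conn c)^2\le 8\,\tau_p(a,b)\,\tau_p(a,c)\,\tau_p(b,c).
\]
\end{thm}

The statement in \cite{Gla24} is for distinct vertices of a connected graph; the other cases are trivial.

\begin{thm}[{Lyons--Schramm \cite[Theorem 4.1]{LS99}, Tang \cite[Theorem 1.3]{Tang19}}]\label{thm:decay}
If Bernoulli$(p)$ percolation on a quasi-transitive graph has more than one infinite cluster with positive probability (equivalently, a.s.), then $\inf_{u,v}\tau_p(u,v)=0$.
\end{thm}

Finally, we recall some facts on relative entropy; see \cite{CT06}. For probability measures $\mu,\nu$ on $\{0,1\}^n$ let $\KL(\mu\|\nu):=\sum_\xi\mu(\xi)\log(\mu(\xi)/\nu(\xi))$, and write $\kl(s\|t)$ for the relative entropy of Bernoulli$(s)$ with respect to Bernoulli$(t)$. Pinsker's inequality states that $2|\mu(\cE)-\nu(\cE)|^2\le\KL(\mu\|\nu)$ for every event $\cE$. We also have
\begin{equation}\label{eq:kl}
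2(s-t)^2\le\kl(s\|t)\le\frac{(s-t)^2}{t(1-t)},
\end{equation}
and, denoting the coordinates by $X_1,\dots,X_n$, the chain rule
\begin{equation}\label{eq:chain}
\KL(\mu\|\nu)=\sum_{t=1}^n\E_\mu\kl\bigl(\mu(X_t=1\mid X_1,\dots,X_{t-1})\,\big\|\,\nu(X_t=1\mid X_1,\dots,X_{t-1})\bigr).
\end{equation}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Main results}\label{sec:main}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
Our main theorem is the following. Its case $r=1$ answers Question~\ref{ques:HPS}.

\begin{thm}[Cluster repulsion]\label{thm:repulsion}
Let $G$ be a quasi-transitive graph and $p\in[0,1]$. Then $\pr_p$-a.s., for any two distinct clusters $C,C'$ and every $r\ge1$, only finitely many vertices of $C$ are within distance $r$ of $C'$.
\end{thm}

\subsection{The law of a third cluster}
The key step in the proof needs no assumption on the graph.

\begin{thm}\label{thm:separation}
Let $G$ be any graph, $q\in(0,1)$, $x,y,a,b\in V$, and $Z\subseteq V$ finite. Set
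\[
\cA:=\{x\conn a,\ y\conn b,\ x\nconn y\},\qquad \cA_Z:=\cA\cap\{Z\cap(C(x)\cup C(y))=\emptyset\},
\]
and assume that $\pr_q(\cA_Z)>0$. Then for every event $\cE$ determined by the clusters of the vertices of $Z$,
\[
\bigl|\pr_q(\cE\mid\cA_Z)-\pr_q(\cE)\bigr|^2\le\frac1{q(1-q)}\log\frac{\pr_q(\cA)}{\pr_q(\cA_Z)}.
\]
\end{thm}

The bound depends only on $q$ and on the conditional probability of $\cA_Z$ given $\cA$, however small $\pr_q(\cA)$ may be. Relative entropy along an exploration was used to compare different values of $p$ by Dewan and Muirhead \cite{DM23} and by Hutchcroft \cite{Hut22}. Here we use it to compare different conditionings.

Theorem~\ref{thm:separation} is false for site percolation. For example, take the star with three leaves $x=a$, $y=b$, and $z$, and let $Z=\{z\}$. Then $\cA_Z=\cA$, but $\cA$ forces the center to be closed. This is the same distinction between bond and site percolation that was studied by Gladkov and Zimin \cite{GZ24}; see also \cite[Theorem 1.3]{Gla24}. Our method therefore leaves the first part of the next question open, and it does not address the second.

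\begin{ques}
Does Theorem~\ref{thm:repulsion} hold for site percolation on nonunimodular graphs? In the monotone coupling of bond percolation, does it hold a.s.\ for all $p$ simultaneously?
\end{ques}

\subsection{Merging of clusters and the Wired Minimal Spanning Forest}
The remaining two results have much shorter proofs. The first was proved for unimodular graphs in \cite[Theorem 1.5]{HPS99}, where it is asked whether unimodularity is needed. For nonunimodular graphs and $p_2>p_h$ it was proved in \cite{BCRTT}. We settle the remaining case.

\begin{thm}[Relentless merging]\label{thm:merging}
Let $G$ be a quasi-transitive graph. Then a.s., for all $p_c<p_1<p_2<p_u$, every infinite cluster of $G[p_2]$ contains infinitely many infinite clusters of $G[p_1]$.
\end{thm}

Recall that $\wmsf$ is obtained by deleting every edge whose label is the largest on some cycle or bi-infinite simple path. Lyons, Peres, and Schramm \cite[Theorem 3.12]{LPS06} showed that its trees are one-ended on unimodular quasi-transitive graphs with no infinite cluster at $p_c$, and asked about nonunimodular transitive graphs \cite[Section 6]{LPS06}. We deduce the answer from a theorem of Hermon and Hutchcroft \cite{HH21}, independently of our other results.

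\begin{thm}\label{thm:wmsf}
Let $G$ be a nonamenable transitive graph, for instance any nonunimodular transitive graph. Then a.s.\ every tree of $\wmsf(G)$ has exactly one end.
\end{thm}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The law of a third cluster}\label{sec:separation}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
If we condition on one of the two clusters, then what remains of $\cA$ is an increasing event, and its effect on a third cluster is easy to bound. Since the two clusters are disjoint, their effects on each step of an exploration add up. This lets us combine the two bounds.

\begin{proof}[Proof of Theorem~\ref{thm:separation}]
Write $\pr=\pr_q$, $\mu:=\pr(\,\cdot\mid\cA_Z)$, and $\ell:=\log(\pr(\cA)/\pr(\cA_Z))$.

\textbf{Step 1: the exploration.} Fix an enumeration of $E$ by natural numbers, and declare the vertices of $Z$ visited. At step $t\ge1$, examine the first unexamined edge that has a visited endpoint. Let $w_t$ be its other endpoint (either endpoint, if both are visited). Let $X_t=1$ if the edge is open, in which case $w_t$ is declared visited, and $X_t=0$ otherwise. If there is no edge to examine, set $X_t=0$. Such steps contribute nothing to the sums below, and we ignore them. Let $\cF_t:=\sigma(X_1,\dots,X_t)$ and note that $w_t$ is $\cF_{t-1}$-measurable. Every edge incident to the cluster of a vertex of $Z$ is eventually examined, so $\cE\in\sigma(\bigcup_t\cF_t)$.

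Under $\pr$, we have $\pr(X_t=1\mid\cF_{t-1})=q$. The event $\cA_Z$ is determined by the vertex sets $C(x)$ and $C(y)$, and on this event the exploration visits neither of them. Since they are disjoint on $\cA_Z$, the Markov property gives
\begin{equation}\label{eq:hazard}
\mu\bigl(X_t=1\mid\cF_{t-1},C(x),C(y)\bigr)=q\bigl(1-\ind\{w_t\in C(x)\}-\ind\{w_t\in C(y)\}\bigr).
\end{equation}
Define
\[
\alpha_t:=\mu(w_t\in C(x)\mid\cF_{t-1}),\qquad \beta_t:=\mu(w_t\in C(y)\mid\cF_{t-1}).
\]
Fix $n$, and write $\KL_n$ for the relative entropy between the laws of $(X_1,\dots,X_n)$ under two given measures. By \eqref{eq:hazard} we have $\mu(X_t=1\mid\cF_{t-1})=q(1-\alpha_t-\beta_t)$. Hence \eqref{eq:chain} and the upper bound in \eqref{eq:kl} yield
\begin{equation}\label{eq:upper}
\KL_n(\mu\|\pr)\le\frac{q}{1-q}\sum_{t\le n}\E_\mu(\alpha_t+\beta_t)^2\le\frac{2q}{1-q}\sum_{t\le n}\E_\mu\bigl[\alpha_t^2+\beta_t^2\bigr].
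\end{equation}

\textbf{Step 2: conditioning on one cluster.} Let $\pr^B$ and $\mu^B$ be the conditional laws of $\pr$ and $\mu$ given $C(y)=B$. For $\mu$-a.e.\ value $B$ of $C(y)$, the set $B$ contains $b$ and misses $Z\cup\{x\}$, we have $\pr^B(\cA_Z)>0$, and $\mu^B=\pr^B(\,\cdot\mid\cA_Z)$. For such $B$, the number $\pr^B(\cA)$ is the probability that $x\conn a$ in percolation on $G-B$.

On $\cA_Z$ there is an open path from $x$ to $a$ in $G-B$ that avoids all visited vertices, and so uses no examined edge. Under $\pr^B$, given $\cF_n$, the unexamined edges of $G-B$ are independent and open with probability $q$. Therefore
\[
\pr^B(\cA_Z\mid\cF_n)\le\pr^B(\cA).
\]
Thus on $\cF_n$ the density of $\mu^B$ with respect to $\pr^B$ is at most $\pr^B(\cA)/\pr^B(\cA_Z)$. Under $\mu$, the law of $B=C(y)$ has density $\pr^B(\cA_Z)/\pr(\cA_Z)$ with respect to its law under $\pr$. Averaging over $B$ and using Jensen's inequality, we get
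\begin{equation}\label{eq:oneside}
\E_\mu\KL_n(\mu^B\|\pr^B)\le\E_\mu\log\frac{\pr^B(\cA)}{\pr^B(\cA_Z)}\le\log\E_\mu\frac{\pr^B(\cA)}{\pr^B(\cA_Z)}\le\ell.
\end{equation}

We now bound the left-hand side from below. Let $\alpha_t^B:=\mu^B(w_t\in C(x)\mid\cF_{t-1})$. By the Markov property and \eqref{eq:hazard},
\[
\pr^B(X_t=1\mid\cF_{t-1})=q\ind\{w_t\notin B\},\qquad \mu^B(X_t=1\mid\cF_{t-1})=q\ind\{w_t\notin B\}-q\alpha_t^B.
\]
So \eqref{eq:chain} and the lower bound in \eqref{eq:kl} give $\KL_n(\mu^B\|\pr^B)\ge2q^2\sum_{t\le n}\E_{\mu^B}(\alpha_t^B)^2$. Since $\alpha_t=\E_\mu[\alpha_t^{C(y)}\mid\cF_{t-1}]$, Jensen's inequality and \eqref{eq:oneside} imply
\begin{equation}\label{eq:alpha}
\sum_{t\le n}\E_\mu\alpha_t^2\le\frac{\ell}{2q^2}.
\end{equation}

\textbf{Step 3: conclusion.} Exchanging $(x,a)$ and $(y,b)$ shows that \eqref{eq:alpha} also holds with $\beta_t$ in place of $\alpha_t$. By \eqref{eq:upper}, $\KL_n(\mu\|\pr)\le2\ell/(q(1-q))$. Pinsker's inequality gives the claimed bound for all events in $\cF_n$. The bound does not depend on $n$, so it extends by approximation to $\sigma(\bigcup_n\cF_n)$.
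\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Gates are rare}\label{sec:gates}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
Consider percolation on a graph $H$ with a root $x$ and a set $W$ of vertices. For distinct $u,v\in C(x)\cap W$, we say that $v$ is a \textbf{descendant} of $u$ if every open path from $x$ to $v$ contains $u$; here $u=x$ is allowed. A vertex of $C(x)\cap W$ with at least $n$ descendants is an \textbf{$n$-gate}. The proof of the next lemma adapts the usual argument that a branching process cannot survive with a bounded population.

\begin{lem}\label{lem:gates}
For every $\Delta\ge1$, $p<1$, and $\eps>0$ there is $n$ with the following property. For every graph $H$ with degrees at most $\Delta$, every choice of $x$ and $W$, and every $q\le p$,
\[
\E_q\bigl[\text{number of $n$-gates}\bigr]\le\eps\,\E_q|C(x)\cap W|.
\]
\end{lem}

\begin{proof}
Choose an integer $M\ge4/\eps$, set $\kappa:=(1-p)^{\Delta M}$, and choose $m\ge1$ with $(1-\kappa)^m\le\eps/2$. We show that $n:=2mM$ works.

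Fix $u\in W$. Let $S$ be the cluster of $x$ in $H-\{u\}$, with $S=\emptyset$ if $u=x$. Revealing the edges incident to $S$ determines whether $u\in C(x)$. If so, the descendants of $u$ are the vertices of $W\setminus\{u\}$ connected to $u$ in $H-S$, where the configuration is still Bernoulli$(q)$. We divide them into generations. Let $D_0(u):=\{u\}$. Let $D_{j+1}(u)$ be the set of vertices of $W$, not in an earlier generation, that can be reached from $D_j(u)$ by an open path in $H-S$ with no interior vertex in $W$.

The generations up to $D_j(u)$ can be found by examining only the edges incident to earlier generations and to the vertices outside $W$ reached along the way. If all the edges incident to $D_j(u)$ that are still unexamined are closed, then all later generations are empty. Call a generation $D_j(u)$, $j\ge1$, \emph{small} if $1\le|D_j(u)|\le M$. Conditionally on the past, a small generation is thus the last nonempty one with probability at least $\kappa$. Call $u$ \emph{slow} if it has more than $m$ small generations. Then
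\[
\pr_q(u\in C(x),\ u\text{ is slow})\le(1-\kappa)^m\,\pr_q(u\in C(x)),
\]
so the expected number of slow vertices is at most $\frac\eps2\E_q|C(x)\cap W|$.

The other gates can be counted deterministically. Let $D(u):=D_1(u)\cup\dots\cup D_{2m}(u)$. If $u$ is an $n$-gate that is not slow, then
\begin{equation}\label{eq:fertile}
|D(u)|\ge mM.
\end{equation}
Indeed, if one of these $2m$ generations is empty, then $D(u)$ contains all descendants of $u$. Otherwise at least $m$ of them have more than $M$ elements.

Next, each $v\in C(x)\cap W$ belongs to $D(u)$ for at most $2m$ vertices $u$. To see this, fix a simple open path from $x$ to $v$. It contains all such vertices; let $u_1$ be the first. Since $v\in D(u_1)$, there is an open walk from $u_1$ to $v$ containing at most $2m$ vertices of $W\setminus\{v\}$. Following the path up to $u_1$ and then this walk, we go from $x$ to $v$, and so we meet every $u$ with $v\in D(u)$. None of these occurs before $u_1$, so they all lie on the walk.

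Consequently $\sum_u|D(u)|\le2m|C(x)\cap W|$. By \eqref{eq:fertile}, the number of $n$-gates that are not slow is at most $\frac2M|C(x)\cap W|\le\frac\eps2|C(x)\cap W|$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Cluster repulsion}\label{sec:repulsion}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
For vertices $x,y$, let $N(x,y)$ be the number of edges between $C(x)$ and $C(y)$ if $x\nconn y$, and $0$ otherwise. Similarly, if $x\nconn y$, let $Y_n(x,y)$ be the number of $n$-gates for the root $x$ and the set $W$ of vertices outside $C(y)$ that are adjacent to $C(y)$; otherwise let $Y_n(x,y)=0$. We drop $(x,y)$ from the notation when these vertices are fixed.

We start with a standard consequence of monotonicity.

\begin{lem}\label{lem:good_q}
Let $G$ be any graph and $p\in(0,1)$, and suppose that $\pr_p(N=\infty)>\delta>0$. Then for every $k$ there is $q\in[p/2,p)$ such that $\E_qN<\infty$ and $\pr_q(N\ge k)\ge\delta$.
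\end{lem}

\begin{proof}
Given $G[q]$, each closed edge belongs to $G[q+\eps]$ independently with probability at least $\eps$. Hence
\[
\tau_{q+\eps}(x,y)-\tau_q(x,y)\ge\E_q\bigl[1-(1-\eps)^N\bigr].
\]
By Fatou's lemma, $\E_qN<\infty$ wherever the monotone function $q\mapsto\tau_q(x,y)$ has a finite derivative, and thus for a.e.\ $q$.

Moreover, $G[p]=\bigcup_{q<p}G[q]$ a.s. On the event that $N=\infty$ in $G[p]$, the clusters of $x$ and $y$ in $G[q]$ are distinct and increase to those in $G[p]$ as $q\nearrow p$. So $\liminf_{q\nearrow p}\pr_q(N\ge k)>\delta$, and the lemma follows.
\end{proof}

The next proposition is the heart of the proof. The point is that $c$ does not depend on $n$.

\begin{prop}\label{prop:planting}
Let $G$ be a $2$-connected quasi-transitive graph, $x,y$ adjacent vertices, $\delta>0$, and $p\in(0,1)$ such that $\inf_{u,v}\tau_p(u,v)=0$. Then there is $c>0$ with the following property. For every $n\ge1$ there is $k$ such that, for all $q\in[p/2,p]$,
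\[
\pr_q(N\ge k)\ge\delta\qquad\Longrightarrow\qquad\E_qY_n\ge c\,\E_qN.
\]
\end{prop}

\begin{proof}
Let $\sigma:=\min\{q(1-q):q\in[p/2,p]\}>0$. Choose $\eta>0$ so small that
\begin{equation}\label{eq:eta}
4\sqrt{8\eta}\le\frac12\qquad\text{and}\qquad-\log\bigl(1-4\sqrt{8\eta}\bigr)\le\frac{\sigma\delta^2}4.
\end{equation}

\textbf{Step 1: a bounded region around each edge.} Take pairs $(u_j,v_j)$ with $\tau_p(u_j,v_j)\to0$. By quasi-transitivity we may assume that the $u_j$ lie in a finite set, and we can find automorphisms $\gamma_j$ with $\dist(v_j,\gamma_jx)$ bounded. Harris's inequality gives
\[
\tau_p(u_j,v_j)\ge p^{\dist(u_j,u)+\dist(v,v_j)}\,\tau_p(u,v)\qquad\text{for all }u,v.
\]
Hence $\tau_p(u,\gamma_jx)\to0$ and $\tau_p(u,\gamma_jy)\to0$ for every fixed $u$. For each edge $e=e_0$ we can therefore successively choose edges $e_1,e_2,e_3$ in the $\Aut(G)$-orbit of $\{x,y\}$ such that
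\begin{equation}\label{eq:far}
\tau_p(u,v)\le\eta\qquad\text{whenever }u\in e_i,\ v\in e_j,\ 0\le i<j\le3.
\end{equation}
In particular these four edges are disjoint. Let $F_e$ be the set of their eight endpoints.

Any two edges of a $2$-connected graph lie on a common cycle. Let $\Lambda_e$ be the union of three cycles that pass through $e$ and through $e_1,e_2,e_3$, respectively. This is a finite $2$-connected subgraph containing $F_e$. By making these choices for one edge in each orbit and transporting them by automorphisms, we ensure that every $\Lambda_e$ has at most $L$ vertices, for some constant $L$. Then every vertex belongs to $\Lambda_e$ for at most $\Delta^{L+1}$ edges $e$.

Given $n$, set $k:=\Delta L+(\Delta L)^2\Delta n$, and fix $q\in[p/2,p]$ with $\pr_q(N\ge k)\ge\delta$. Define
\[
h(a,b):=\pr_q(x\conn a,\ y\conn b,\ x\nconn y),\qquad h_e:=\max_{a,b\in F_e}h(a,b).
\]
Then
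\begin{equation}\label{eq:sum_h}
\E_qN=\sum_{\{u,v\}\in E}\bigl(h(u,v)+h(v,u)\bigr)\le2\sum_{e\in E}h_e.
\end{equation}

\textbf{Step 2: finding a second pair of clusters.} Fix $e$ with $h_e>0$, and choose $a,b\in F_e$ with $h(a,b)=h_e$. One of $e_1,e_2,e_3$ contains neither $a$ nor $b$; call it $Z=\{z,z'\}$. Let $\cA$ and $\cA_Z$ be as in Theorem~\ref{thm:separation}, so that $\pr_q(\cA)=h_e$.

Let $\tau^B$ be the two-point function of Bernoulli$(q)$ percolation on $G-B$, taken to be $0$ if one of its arguments is in $B$. By the Markov property, for every vertex $v$,
\[
h(v,b)=\E_q\bigl[\ind\{b\in C(y)\}\,\tau^{C(y)}(x,v)\bigr].
\]
Now let $v\in Z$. By \eqref{eq:far} we have $\tau^B(a,v)\le\eta$ for all $B$. We condition on $C(y)$, apply Theorem~\ref{thm:gladkov} in $G-C(y)$, and then use the Cauchy--Schwarz inequality:
\begin{align*}
\pr_q\bigl(\cA,\ v\in C(x)\bigr)&\le\sqrt{8\eta}\;\E_q\Bigl[\ind\{b\in C(y)\}\sqrt{\tau^{C(y)}(x,a)\,\tau^{C(y)}(x,v)}\Bigr]\\
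&\le\sqrt{8\eta}\,\sqrt{h(a,b)\,h(v,b)}\le\sqrt{8\eta}\;h_e.
\end{align*}
The last inequality holds because $(a,b)$ is a maximizer. Conditioning on $C(x)$ instead gives the same bound for $\pr_q(\cA,\ v\in C(y))$. Therefore
\[
\pr_q(\cA_Z)\ge\bigl(1-4\sqrt{8\eta}\bigr)\pr_q(\cA).
\]
The event $\cE:=\{N(z,z')\ge k\}$ is determined by the clusters of $z$ and $z'$. It has probability at least $\delta$, since $Z$ is in the orbit of $\{x,y\}$. Theorem~\ref{thm:separation} and \eqref{eq:eta} give $\pr_q(\cE\mid\cA_Z)\ge\delta/2$, and so
\begin{equation}\label{eq:two_pairs}
\pr_q(\cA_Z\cap\cE)\ge\frac\delta4\,h_e.
\end{equation}

\textbf{Step 3: creating a gate.} Write $\Lambda=\Lambda_e$ and fix $\omega\in\cA_Z\cap\cE$. The clusters of $x,y,z,z'$ in $\omega$ are distinct, and all four meet $\Lambda$. Call the clusters of the restriction of $\omega$ to $G-V(\Lambda)$ \emph{pieces}. Every piece contained in one of the four clusters is joined to $\Lambda$ by an open edge, so there are at most $\Delta L$ such pieces.

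At most $\Delta L$ of the edges between $C(z)$ and $C(z')$ are incident to $\Lambda$. By the choice of $k$, there are pieces $Q\subseteq C(z)$ and $Q'\subseteq C(z')$ with at least $\Delta n$ edges between them. Each of $Q,Q'$ then has at least $n$ vertices adjacent to the other. Select open edges joining $Q$ and $Q'$ to vertices $t$ and $t'$ of $\Lambda$, respectively.

If $x\notin\Lambda$, let $R$ be the piece containing $x$, and select an open edge joining $R$ to a vertex $s$ of $\Lambda$. If $x\in\Lambda$, let $R=\emptyset$ and $s=x$. Define $R'$ and $s'$ from $y$ in the same way.

The vertices $s,s',t,t'$ are distinct, since they lie in distinct clusters. As $\Lambda$ is $2$-connected, Menger's theorem provides two vertex-disjoint paths in $\Lambda$ from $\{s,s'\}$ to $\{t,t'\}$. After exchanging $(Q,t)$ with $(Q',t')$ if necessary, we may assume that one of them, $P$, joins $s$ to $t$, and the other, $P'$, joins $s'$ to $t'$. Take a shortest path in $\Lambda$ from $P'$ to $P$. Let $u\in P$ be its last vertex, and let $P''$ be the path with $u$ removed.

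Define $\omega^*$ by closing all edges incident to $\Lambda$, and then opening the selected edges and the edges of $P$, $P'$, and $P''$. In $\omega^*$ the clusters of $x$ and $y$ have the disjoint vertex sets
\[
R\cup P\cup Q\qquad\text{and}\qquad R'\cup P'\cup P''\cup Q'.
\]
The vertex $u$ and at least $n$ vertices of $Q$ are adjacent to the cluster of $y$. Every open path from $x$ to $Q$ traverses all of $P$, and hence contains $u$. So $u$ is an $n$-gate in $\omega^*$.

\textbf{Step 4: summing over edges.} The configurations $\omega$ and $\omega^*$ differ only on the at most $\Delta L$ edges incident to $\Lambda_e$. By \eqref{eq:energy} and \eqref{eq:two_pairs},
\[
\pr_q\bigl(x\nconn y\text{ and $\Lambda_e$ contains an $n$-gate}\bigr)\ge\sigma^{\Delta L}\,\frac\delta4\,h_e.
\]
Summing over $e$ and using \eqref{eq:sum_h}, we get $\Delta^{L+1}\,\E_qY_n\ge\sigma^{\Delta L}\frac\delta8\,\E_qN$. Neither $L$ nor $\sigma$ depends on $n$ or $q$, so the proof is complete.
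\end{proof}

We need one more elementary lemma to pass from distance one to larger distances. Its second case is used in Section~\ref{sec:merging}.

\begin{lem}\label{lem:layers}
Let $G$ be any graph, $p>0$, and $x,y\in V$. Let $I$ be either $C(x)\setminus C(y)$ or the union of all infinite clusters other than $C(y)$. Then $\pr_p$-a.s., if only finitely many vertices of $I$ are adjacent to $C(y)$, then for every $r$ only finitely many are within distance $r$ of $C(y)$.
\end{lem}

\begin{proof}
Condition on $C(y)=B$, and let $S_r$ be the set of vertices at distance exactly $r$ from $B$. By induction it suffices to show that, for $r\ge1$, a.s.\ $I\cap S_{r+1}$ is finite whenever $I\cap S_r$ is.

Fix a finite set $F\subseteq S_r$. Let $I_F$ be the cluster of $x$ (empty if $x$ has been deleted), resp.\ the union of all infinite clusters, in the configuration restricted to $G-(B\cup(S_r\setminus F))$. On the event $\{I\cap S_r=F\}$ we have $I=I_F$, and all edges from $I_F$ to $S_r\setminus F$ are closed. The states of the edges of $G-B$ incident to $S_r\setminus F$ are independent of $I_F$, so on this event there are a.s.\ only finitely many edges from $I$ to $S_r$. Every vertex of $S_{r+1}$ has a neighbor in $S_r$, hence $I\cap S_{r+1}$ is finite. There are countably many choices of $F$, which concludes the proof.
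\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:repulsion}]
The cases $p\in\{0,1\}$ are trivial, and by Lemma~\ref{lem:layers} it suffices to treat $r=1$. Suppose that with positive probability two distinct clusters are joined by infinitely many edges.

We first reduce to the $2$-connected case, as in \cite{BCRTT}. Two edges joining the same two clusters form a cycle together with an open path in each cluster. So all edges between two given clusters, and these paths, lie in a single block (maximal $2$-connected subgraph) of $G$. There are countably many blocks, hence our assumption also holds for percolation on some infinite block $H$. The blocks are edge-disjoint, so an automorphism of $G$ that maps some edge of $H$ into $H$ preserves $H$. Since $G$ has finitely many orbits of edges, $H$ is quasi-transitive. We may therefore assume that $G$ is $2$-connected.

Choose adjacent vertices $x,y$ and $\delta>0$ with $\pr_p(N(x,y)=\infty)>\delta$. On this event there are two infinite clusters, so $\inf_{u,v}\tau_p(u,v)=0$ by Theorem~\ref{thm:decay}. Let $c$ be given by Proposition~\ref{prop:planting}. Let $n$ be given by Lemma~\ref{lem:gates} with $\eps=c/2$, and then let $k\ge1$ be given by Proposition~\ref{prop:planting} for this $n$. Finally, let $q$ be given by Lemma~\ref{lem:good_q} for this $k$. Then $0<\E_qN<\infty$ and
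\[
\E_qY_n\ge c\,\E_qN.
\]
On the other hand, condition on $C(y)=B$ with $x\notin B$, and apply Lemma~\ref{lem:gates} to the graph $G-B$ and the set $W$ of its vertices that are adjacent to $B$. Since $|C(x)\cap W|\le N$, averaging over $B$ gives
\[
\E_qY_n\le\frac c2\,\E_qN,
\]
a contradiction.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Relentless merging}\label{sec:merging}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
The next proposition is the analog of \cite[Proposition 7.1]{HPS99} for light clusters. Its proof reveals the configuration in order of decreasing weight, in the spirit of \cite{Tim06b}.

\begin{prop}\label{prop:neighbors}
Let $G$ be a nonunimodular quasi-transitive graph and $p\in(0,1)$. Then $\pr_p$-a.s.\ every infinite light cluster is adjacent to infinitely many infinite clusters.
\end{prop}

\begin{proof}
We may assume that infinite light clusters exist with positive probability. Let $\cL_z$ be the event that $C(z)$ is infinite and contains no vertex of weight greater than $\w(z)$. It depends only on the edges that have an endpoint of weight at most $\w(z)$. Every light cluster has a vertex of maximal weight, so there are $c>0$ and an orbit $O$ such that $\pr_p(\cL_z)=c$ for all $z\in O$. The orbit $O$ contains vertices of arbitrarily small weight. By quasi-transitivity there is thus $r$ such that every vertex $v$ is within distance $r$ of some $z(v)\in O$ with $\w(z(v))\le\w(v)$.

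Fix $x$ and normalize the weights so that $\w(x)=1$. Let $\cF_k$ be generated by the states of the edges whose endpoints both have weight at least $1/k$. Let $\cB_k\in\cF_k$ be the event that the cluster of $x$ formed by these edges has a neighbor $v$ with $\w(v)<1/k$. If $C(x)$ is infinite and light, then $\cB_k$ occurs for every $k$. Let $\cD_k$ be the event that some infinite cluster, all of whose vertices have weight less than $1/k$, is within distance $r+1$ of $C(x)$.

On $\cB_k$ choose $v$ in an $\cF_k$-measurable way. Given $\cF_k$, the event $\cL_{z(v)}$ has probability $c$, and it implies $\cD_k$. The events $\cD_k$ are decreasing in $k$, so
\[
\pr_p(\cD_m\mid\cF_k)\ge c\,\ind_{\cB_k}\qquad\text{for all }k\ge m.
\]
By L\'evy's zero-one law, a.s.\ all the events $\cD_m$ occur when $C(x)$ is infinite and light. A single cluster can witness only finitely many of them, so infinitely many infinite clusters come within distance $r+1$ of $C(x)$. By Lemma~\ref{lem:layers}, infinitely many neighbors of $C(x)$ belong to other infinite clusters. By Theorem~\ref{thm:repulsion}, each of these clusters accounts for only finitely many such neighbors.
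\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:merging}]
By the results of \cite{HPS99,BCRTT} recalled before the statement, we may assume that $G$ is nonunimodular and restrict to $p_c<p_1<p_2\le p_h$. We also use the following theorem of \cite{HPS99}: on a quasi-transitive graph, a.s.\ for all $p_c<s<s'$ every infinite cluster of $G[s']$ contains an infinite cluster of $G[s]$.

Fix rationals $p_c<q<q'<p_h$. All infinite clusters of $G[q]$ are light, so each is adjacent to infinitely many others by Proposition~\ref{prop:neighbors}. Given $G[q]$, each closed edge belongs to $G[q']$ independently with probability at least $q'-q$. So a.s.\ every infinite cluster of $G[q]$ is connected in $G[q']$ to infinitely many others. This holds for all such rationals simultaneously.

Now take rationals $p_1<q<q'<p_2$. An infinite cluster of $G[p_2]$ contains an infinite cluster of $G[q]$, and hence infinitely many. Each of these contains an infinite cluster of $G[p_1]$.
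\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Ends of the Wired Minimal Spanning Forest}\label{sec:wmsf}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
In this section $G$ is a nonamenable transitive graph with a fixed vertex $o$. We use two known facts. First, $G[p_c]$ has no infinite cluster a.s.\ \cite{Hut16}. Second, by \cite[Theorem 1.1]{HH21}, for every $s\in(p_c,1)$ there is $\lambda>1$ such that
\begin{equation}\label{eq:HH}
\E_s\bigl[\lambda^{|C(o)|}\,\ind\{|C(o)|<\infty\}\bigr]<\infty.
\end{equation}

\begin{lem}\label{lem:finite_chain}
For every $s\in(p_c,1]$ there are rationals $0<p<s\le p'\le1$ such that a.s.\ every infinite simple path in $G[p']$ meets an infinite cluster of $G[p]$.
\end{lem}

\begin{proof}
For a finite connected subgraph $K$, let $\partial K$ be the set of edges not in $K$ that have at least one endpoint in $K$. We first choose $p$ and $p'$ so that
\begin{equation}\label{eq:animals}
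\sum_{K\ni o}(p')^{|E(K)|}(1-p)^{|\partial K|}<\infty,
\end{equation}
where the sum is over finite connected subgraphs. For $s<1$, note that $s^{|E(K)|}(1-s)^{|\partial K|}$ is the $\pr_s$-probability that the open cluster of $o$ equals $K$, and that $|E(K)|+|\partial K|\le\Delta|V(K)|$. So \eqref{eq:animals} follows from \eqref{eq:HH} once $p$ and $p'$ are close enough to $s$. For $s=1$ take $p'=1$. The number of subgraphs $K\ni o$ with $n$ vertices grows at most exponentially in $n$, and $|\partial K|$ is at least a constant multiple of $n$ by nonamenability. So \eqref{eq:animals} holds for $p$ close enough to $1$.

A \emph{chain} is a sequence $(K_0,e_1,K_1,\dots,e_k,K_k)$, where the $K_i$ are distinct finite clusters of $G[p]$, $o\in K_0$, and $e_i$ is an edge from $K_{i-1}$ to $K_i$ with $p<U_{e_i}\le p'$. A chain is determined by the set $T=\{e_1,\dots,e_k\}$ and the connected subgraph $K=K_0\cup\dots\cup K_k\cup T$. A given pair $(K,T)$ arises from a chain with probability at most
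\[
p^{|E(K)|-|T|}(p'-p)^{|T|}(1-p)^{|\partial K|}.
\]
Summing over $T\subseteq E(K)$ and then over $K$, we see from \eqref{eq:animals} that there are a.s.\ finitely many chains.

Suppose that an infinite simple path from $o$ in $G[p']$ meets only finite clusters of $G[p]$. It visits each of them finitely often, so its successive last exits from these clusters produce chains of every length. Hence a.s.\ there is no such path. The same holds for every starting vertex.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:wmsf}]
The trees of $\wmsf$ are infinite \cite{LPS06}, so it suffices to rule out a bi-infinite simple path $\pi\subseteq\wmsf$. Lemma~\ref{lem:finite_chain} produces only countably many pairs $(p,p')$. We work on the a.s.\ event that its conclusion holds for all of them, that the labels are distinct, and that $G[p_c]$ has no infinite cluster.

Let $s:=\sup_{e\in\pi}U_e$. Then $s>p_c$. The supremum is not attained, since the edge attaining it would have been deleted. Take $p<s\le p'$ as in Lemma~\ref{lem:finite_chain}. Infinitely many edges of $\pi$ have labels greater than $p$, so this is also true for one of its two halves. That half lies in $G[p']$, so each of its tails meets an infinite cluster of $G[p]$.

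We can therefore find a finite segment of $\pi$ that contains a label greater than $p$ and whose two endpoints lie in infinite clusters of $G[p]$. Let $e$ be the edge of this segment with the largest label. Then both endpoints of $e$ lie in infinite clusters of $\{f:U_f<U_e\}$. If these clusters coincide, then $e$ has the largest label on a cycle. If not, it has the largest label on a bi-infinite simple path. In either case $e\notin\wmsf$, a contradiction.
\end{proof}

\begin{thebibliography}{BCRTT25}

\bibitem[BCRTT25]{BCRTT}
S.~Bell, T.~Chu, O.~Rodgers, G.~Terlov, and A.~Tserunyan.
Heavy repulsion of clusters in Bernoulli percolation.
arXiv:2509.10631.

\bibitem[CCT26]{CCT26}
S.~Chatterjee, Y.~Chen, and G.~Terlov.
$\beta$-skewed maximal spanning forests.
arXiv:2609.11845.

\bibitem[CTT22]{CTT22}
R.~Chen, G.~Terlov, and A.~Tserunyan.
Nonamenable subforests of multi-ended quasi-pmp graphs.
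arXiv:2211.07908.

\bibitem[CT06]{CT06}
T.~M. Cover and J.~A. Thomas.
\emph{Elements of Information Theory}. Second edition, Wiley, 2006.

\bibitem[DM23]{DM23}
V.~Dewan and S.~Muirhead.
Upper bounds on the one-arm exponent for dependent percolation models.
\emph{Probab. Theory Related Fields} 185 (2023), 41--88.

\bibitem[Gla24]{Gla24}
N.~Gladkov.
Percolation inequalities and decision trees.
arXiv:2408.08457.

\bibitem[GZ24]{GZ24}
N.~Gladkov and A.~Zimin.
Bond percolation does not simulate site percolation.
arXiv:2404.08873.

\bibitem[HPS99]{HPS99}
O.~H\"aggstr\"om, Y.~Peres, and R.~H. Schonmann.
Percolation on transitive graphs as a coalescent process: relentless merging followed by simultaneous uniqueness.
In \emph{Perplexing Problems in Probability}, Progr. Probab. 44, Birkh\"auser, 1999, 69--90.

\bibitem[HH21]{HH21}
J.~Hermon and T.~Hutchcroft.
Supercritical percolation on nonamenable graphs: isoperimetry, analyticity, and exponential decay of the cluster size distribution.
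\emph{Invent. Math.} 224 (2021), 445--486.

\bibitem[Hut16]{Hut16}
T.~Hutchcroft.
Critical percolation on any quasi-transitive graph of exponential growth has no infinite clusters.
\emph{C. R. Math. Acad. Sci. Paris} 354 (2016), 944--947.

\bibitem[Hut20]{Hut20}
T.~Hutchcroft.
Nonuniqueness and mean-field criticality for percolation on nonunimodular transitive graphs.
\emph{J. Amer. Math. Soc.} 33 (2020), 1101--1165.

\bibitem[Hut22]{Hut22}
T.~Hutchcroft.
On the derivation of mean-field percolation critical exponents from the triangle condition.
\emph{J. Stat. Phys.} 189 (2022); arXiv:2106.06400.

\bibitem[LP16]{LP16}
R.~Lyons and Y.~Peres.
\emph{Probability on Trees and Networks}. Cambridge University Press, 2016.

\bibitem[LPS06]{LPS06}
R.~Lyons, Y.~Peres, and O.~Schramm.
Minimal spanning forests.
\emph{Ann. Probab.} 34 (2006), 1665--1692.

\bibitem[LS99]{LS99}
R.~Lyons and O.~Schramm.
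Indistinguishability of percolation clusters.
\emph{Ann. Probab.} 27 (1999), 1809--1836.

\bibitem[Tan19]{Tang19}
P.~Tang.
Heavy Bernoulli-percolation clusters are indistinguishable.
\emph{Ann. Probab.} 47 (2019), 4077--4115.

\bibitem[TT25]{TT25}
G.~Terlov and \'A.~Tim\'ar.
Weighted-amenability and percolation.
arXiv:2502.02560.

\bibitem[Tim06a]{Tim06a}
\'A.~Tim\'ar.
Neighboring clusters in Bernoulli percolation.
\emph{Ann. Probab.} 34 (2006), 2332--2343.

\bibitem[Tim06b]{Tim06b}
\'A.~Tim\'ar.
Percolation on nonunimodular transitive graphs.
\emph{Ann. Probab.} 34 (2006), 2344--2364.

\end{thebibliography}
\end{document}
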